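\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ud}{\,\mathrm d}

\begin{document}

\title[The Hilbert transform and Ruan's problem]{The Hilbert transform and Ruan's problem on the column Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the column Hilbert space $C$ fails the operator space UMD property $\mathrm{OUMD}_p$ for every $1<p<\infty$, which answers a question of Ruan. More generally, the Haagerup tensor product $C_{p_0}\otimes_h\cdots\otimes_h C_{p_r}$ is a UMD Banach space if and only if
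$$V=\sum_{j=1}^r\Bigl|\frac1{p_{j-1}}-\frac1{p_j}\Bigr|<1,$$
which solves a problem of Qiu. For $V<1$ we show that the Hilbert transform with values in this space has norm at least $\tan(\pi(1+V)/4)$; by a recent theorem of Long, this bound is exact. As an application, we determine all pairs $(p,q)$ for which $S_q$ or $\ell_q$ has $\mathrm{OUMD}_p$.
\end{abstract}

\keywords{Hilbert transform, UMD spaces, operator spaces, Haagerup tensor product, Ramsey's theorem, free multiplicative convolution}
\subjclass[2020]{46L07, 44A15; Secondary: 46B09, 46L52, 46L54}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns conjugate functions with values in vector-valued Schatten classes. We begin with the classical setting. For a trigonometric polynomial with coefficients in a complex Banach space $X$, the periodic Hilbert transform is given by
$$\cH\Bigl(\sum_k e^{ik\theta}x_k\Bigr)=-i\sum_k\sgn(k)e^{ik\theta}x_k,\qquad\theta\in\T\simeq(-\pi,\pi].$$
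Let $\hbar_{p,X}$ be its norm on $L^p(\T;X)$, $1<p<\infty$. For scalar functions this norm is $\cot(\pi/(2p^*))$, where $p^*=\max\{p,p'\}$ (Pichorides \cite{Pic} and Cole). By theorems of Burkholder \cite{Bur} and Bourgain \cite{Bou83}, $\hbar_{p,X}$ is finite exactly when $X$-valued martingale differences are unconditional, that is, when $X$ is a UMD space. The simplest examples are Hilbert spaces.

Pisier \cite{Pis98} constructed noncommutative $L_p$-spaces with values in an operator space $E$, among them the Schatten classes $S_p[E]$. He introduced the property $\mathrm{OUMD}_p$, which requires noncommutative martingale differences to be unconditional in these spaces. Here even Hilbert spaces present a difficulty. The following question is due to Z.-J.~Ruan (see \cite{Mus} and \cite[Question 1.1]{Qiu}).

\smallskip
\emph{Does the column Hilbert space $C$ have $\mathrm{OUMD}_p$ for some, or all, $1<p<\infty$?}
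\smallskip

The closest earlier results are those of Musat and Qiu. Musat \cite{Mus} proved that the column subspace $C_q$ of $S_q$ has $\mathrm{OUMD}_p$ for all $1<p,q<\infty$, and stated the same for $S_q$ itself. Qiu \cite{Qiu} showed that the latter statement would answer Ruan's question affirmatively. However, as reported in \cite{Qiu}, Parcet found a gap in its proof. The unaffected part, reproduced in the appendix of \cite{Qiu}, says that $S_q$ has $\mathrm{OUMD}_p$ when
\begin{equation}\label{eq:par}
2\Bigl|\frac1p-\frac1q\Bigr|+\Bigl|1-\frac2q\Bigr|<1.
\end{equation}
All the spaces involved are Haagerup tensor products of column spaces. Qiu therefore asked whether $X=C_{p_0}\otimes_h\cdots\otimes_hC_{p_r}$ is UMD for arbitrary $1<p_j<\infty$.

We show that both questions have negative answers and that \eqref{eq:par} is necessary. With $V=\sum_j|1/p_{j-1}-1/p_j|$, the space $X$ is UMD if and only if $V<1$, and in that range
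\begin{equation}\label{eq:intro}
\hbar_{s,X}\geq\tan\frac{\pi(1+V)}4,\qquad 1<s<\infty.
\end{equation}
The space $S_p[C]$ lies exactly on the boundary $V=1$.

Our approach has a parallel in the work of Os\k ekowski and Yaroslavtsev \cite{OY}. They proved that $\hbar_{p,X}$ is not tied to the circle: it controls every pair of orthogonal, weakly differentially subordinate $X$-valued martingales. They then bounded $\hbar_{p,X}$ from below by recognizing conjugate pairs in another setting, that of decoupled stochastic integrals. We work with conjugate pairs produced by an action of a free group on the line. Ramsey's theorem lets us realize these pairs by finite matrices, for which the passage to $\hbar_{p,X}$ is elementary and loses no constant.

Section 2 collects the background on Haagerup tensor products, triangular truncation and free convolution. Section 3 contains the construction and the proof of the main theorem. In Section 4 we treat $C$, $S_q$ and $\ell_q$, and draw consequences for orthogonal martingales. We use one result from a recent preprint, Long's formula \eqref{eq:long}. It serves only to show that \eqref{eq:intro} is exact; neither \eqref{eq:intro} nor any statement about the UMD or $\mathrm{OUMD}_p$ property depends on it.

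\section{Preliminaries}

\subsection{UMD spaces}
We use the following standard facts (see \cite{HNVW}). UMD spaces have finite cotype. We have $\hbar_{p,X}=\hbar_{p',X^*}$, and $\hbar_{2,X}=1$ for Hilbert spaces. For $1<q<\infty$ the class $S_q$ is UMD (see \cite{Bou86}).

Long \cite{Long} has shown that the Hilbert transform on $L^q(\R;S_q)$ has norm $\cot(\pi/(2q^*))$. The norms on $\R$ and $\T$ coincide by \cite[Theorem 4.3]{OY}, so
\begin{equation}\label{eq:long}
\hbar_{q,S_q}=\cot\frac{\pi}{2q^*}.
\end{equation}

\subsection{Operator spaces}
Let $C_\infty=C$ and $C_1=R$ be the column and row Hilbert spaces, and let $C_p=[C,R]_{1/p}$. For every operator space $E$,
\begin{equation}\label{eq:SpE}
S_p[E]=C_p\otimes_hE\otimes_hC_{p'}
\end{equation}
completely isometrically \cite{Pis98}. The Haagerup tensor product is associative and injective. It commutes, completely isometrically, with complex interpolation (Kouba's theorem, see \cite{Pis96}). A product of column spaces is a column space, a product of row spaces is a row space, and $C\otimes_hR=S_\infty$, $R\otimes_hC=S_1$.

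The space $E$ has $\mathrm{OUMD}_p$ if the $\pm1$ martingale transforms are uniformly bounded on $L_p(\mathcal M;E)$, for all hyperfinite tracial von Neumann algebras $\mathcal M$ and all filtrations. Taking $\mathcal M=L^\infty(\Omega)\otimes M_d$, filtered in the first factor, we see that
\begin{equation}\label{eq:oumd}
E\text{ has }\mathrm{OUMD}_p\quad\Longrightarrow\quad S_p[E]\text{ is UMD}.
\end{equation}

\subsection{Haagerup products as interpolation spaces}\label{sub:chain}
Let $1\le p_0,\dots,p_r\le\infty$ and put
\begin{equation}\label{eq:X}
X=C_{p_0}\otimes_h\cdots\otimes_hC_{p_r},\qquad\Delta_j=\frac1{p_{j-1}}-\frac1{p_j},\qquad V=\sum_{j=1}^r|\Delta_j|.
\end{equation}
By injectivity and density, we may work in the subspaces $H_0\otimes\cdots\otimes H_r$, where the $H_j$ are finite-dimensional coordinate subspaces of $\ell_2$. The \emph{$j$-th cut} of a tensor $x$, $1\le j\le r$, is the matrix obtained by using the indices in $H_0,\dots,H_{j-1}$ for the rows and the other indices for the columns. We write $\|x\|_{j,q}$ for its $S_q$-norm. The norm $\|x\|_2=\|x\|_{j,2}$ does not depend on $j$.

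If $0<V<1$, we also set
\begin{equation}\label{eq:exp}
\kappa_j=\frac{|\Delta_j|}V,\qquad\frac1{q_j}=\frac{1+V\sgn\Delta_j}2,\qquad\frac1p=\sum_j\frac{\kappa_j}{q_j}=\frac12\Bigl(1+\frac1{p_0}-\frac1{p_r}\Bigr).
\end{equation}
The next lemma records the interpolation arguments of \cite{Mus,Qiu}.

\begin{lemma}\label{lem:interp}
The norm of $X$ depends only on $\Delta=(\Delta_j)$. Writing $X=X_\Delta$, we have
\begin{equation}\label{eq:convex}
[X_\Delta,X_{\Delta'}]_\eta=X_{(1-\eta)\Delta+\eta\Delta'},\qquad0<\eta<1.
\end{equation}
If $0<V<1$, then $X$ is obtained from the norms $\|\cdot\|_{j,q_j}$ by iterated complex interpolation with weights $\kappa_j$. In this case contractions on $H_0$ and on $H_r$ act contractively on $X$, and
\begin{equation}\label{eq:prod}
\|x\|_X\le\prod_j\|x\|_{j,q_j}^{\kappa_j},\qquad\|x\|_2^2\le\|x\|_X\prod_j\|x\|_{j,q_j'}^{\kappa_j}.
\end{equation}
\end{lemma}

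\begin{proof}
By Kouba's theorem, interpolation corresponds to taking convex combinations of the vectors $a=(1/p_j)\in[0,1]^{r+1}$. The constant vectors $\mathbf0$ and $\mathbf1$ both give the norm $\|\cdot\|_2$. Suppose that $a$ and $a+c\mathbf1$ lie in the cube, with $0<c<1$. Then so does $b=a/(1-c)$, and
$$a=(1-c)b+c\mathbf0,\qquad a+c\mathbf1=(1-c)b+c\mathbf1.$$
Hence $a$ and $a+c\mathbf1$ give the same norm. This proves the first assertion and \eqref{eq:convex}.

Let $e_j$ be the $j$-th unit vector of $\R^r$. The spaces $X_{e_j}$ and $X_{-e_j}$ have norms $\|\cdot\|_{j,1}$ and $\|\cdot\|_{j,\infty}$. So the vector $V\sgn(\Delta_j)e_j$ gives $\|\cdot\|_{j,q_j}$, and $\Delta$ is the convex combination of these vectors with weights $\kappa_j$. The remaining claims follow by interpolation. For the last inequality, note that $X^*$ is obtained in the same way from the norms $\|\cdot\|_{j,q_j'}$.
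\end{proof}

\subsection{The triangular Hilbert transform}
Suppose that $H_0=H_r=\ell_2(\cI)$, and let $t:\cI\to\Z$ be a function, which we call \emph{time}. Let $\cT$ multiply each coordinate of a tensor by
$$-i\sgn\bigl(t(\alpha)-t(\alpha')\bigr),$$
where $\alpha$ is its first index and $\alpha'$ its last. We use the same symbol for this operation on $\cI\times\cI$ matrices. The following transference is classical (cf.\ \cite{NR,Qiu}).

\begin{lemma}\label{lem:tri}
If $0<V<1$, then $\|\cT x\|_X\le\hbar_{s,X}\|x\|_X$ for all $1<s<\infty$.
\end{lemma}

\begin{proof}
Multiplication of the coordinates by $e^{i\theta(t(\alpha)-t(\alpha'))}$ is an isometry $R_\theta$ of $X$. The conjugate function of $\theta\mapsto R_\theta x$ is $\theta\mapsto R_\theta\cT x$.
\end{proof}

\subsection{Free multiplicative convolution}
Let $\nu$ be a probability measure with compact support in $(0,\infty)$, and put $\psi_\nu(z)=\int\frac{zx}{1-zx}\ud\nu(x)$. This function has an analytic inverse near $(-1,0]$. The $S$-transform is defined there by $\psi_\nu^{-1}(u)=\frac u{1+u}S_\nu(u)$. If $a,b$ are free positive elements with distributions $\mu,\nu$, then $b^{1/2}ab^{1/2}$ has distribution $\mu\boxtimes\nu$, and $S_{\mu\boxtimes\nu}=S_\mu S_\nu$ by Voiculescu's theorem \cite{Voi}.

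Put $\mu_s=\frac12(\delta_{1-s}+\delta_{1+s})$. Linear growth of the support under repeated free multiplication is known from Kargin's work \cite{Kar}. We need a version that is uniform for small variances.

\begin{lemma}\label{lem:free}
Let $0\le s_l<1$ and $\nu=\mu_{s_1}\boxtimes\cdots\boxtimes\mu_{s_m}$. If $v=\sum_ls_l^2\ge1$, then
$$\Bigl(\int x^{q/2}\ud\nu(x)\Bigr)^{1/q}\le4v^{1/2-1/q},\qquad1\le q<\infty.$$
\end{lemma}

\begin{proof}
We have $1+\psi_{\mu_s}(z)=(1-z)/((1-z)^2-s^2z^2)$. Substituting $\psi_{\mu_s}(z)=u$ and $z=u/((1+u)(1+y))$ gives $y(1+(1+u)y)=s^2u$. Consequently,
$$G(u):=\frac1{S_\nu(u)}=\prod_l(1+y_l(u)),\qquad y_l(u)=\frac{2s_l^2u}{1+\sqrt{1+4s_l^2u(1+u)}}.$$
For $|u|\le1/5$ the function $y_l$ is analytic and $|y_l(u)|\le2s_l^2|u|$. Thus $|(1+u)G(u)|\le\frac65e^{2/5}<2$ on the circle $|u|=1/(5v)$. Lagrange inversion and Cauchy's estimate give
$$\int x^k\ud\nu=\frac1k[u^{k-1}]\bigl((1+u)G(u)\bigr)^k\le(10v)^k,\qquad k\ge1.$$
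Hence $\nu$ is supported in $[0,10v]$.

Next, let $z>0$ and $u=-\psi_\nu(-z)\in(0,1)$. Since $0<1+y_l(-u)\le1-s_l^2u$, we get
$$z=\frac u{(1-u)G(-u)}\ge ue^{vu}\ge\frac{e^{vu}-1}v.$$
So $u\le v^{-1}\log(1+vz)$, and
$$\int\sqrt x\ud\nu=-\frac1\pi\int_0^\infty\psi_\nu(-z)\frac{\mathrm dz}{z^{3/2}}\le\frac1{\pi v}\int_0^\infty\log(1+vz)\frac{\mathrm dz}{z^{3/2}}=\frac2{\sqrt v}.$$
The claim follows from $x^{q/2}\le(10v)^{(q-1)/2}\sqrt x$ on the support of $\nu$.
\end{proof}

\section{Main theorem}

We can now state the result in full.

\begin{theorem}\label{thm:main}
Let $1\le p_0,\dots,p_r\le\infty$, and let $X$ and $V$ be as in \eqref{eq:X}. Then $X$ is UMD if and only if $V<1$. In that case
\begin{equation}\label{eq:main}
\hbar_{s,X}\ge\tan\frac{\pi(1+V)}4,\qquad1<s<\infty.
\end{equation}
By \eqref{eq:long}, equality holds when $1/s=(1+1/p_0-1/p_r)/2$.
\end{theorem}

Here is an outline of the proof of \eqref{eq:main}. We construct a unitary matrix $Z$ and a matrix $A$ commuting with it, such that $\cT$ acts on $\varphi(Z)A$ essentially by conjugating the scalar function $\varphi$. The matrix $A$ is a long product of free factors. On the eigenspace $Z=e^{i\theta}$, the effective relative rank of such a product can be made either constant or proportional to $\theta^{-2}$, and we make this choice separately for each cut. The norm of $X$ then induces a lattice seminorm on functions $\varphi$, which we test on a power function, as in the scalar theory.

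The difficulty is to choose a time function for which the long product $A$ moves time by less than one step of $Z$. This is the role of the next lemma. It is a finite form of the amenability of the group of order automorphisms of $\mathbb Q$, which Pestov \cite{Pes} derived from Ramsey's theorem. Related distributions appear in \cite{GST}. For Hilbert transforms associated with group actions on trees and lines, see \cite{MR,GPX}.

\begin{lemma}\label{lem:ramsey}
Let $g_0,g_1:\R\to\R$ be strictly increasing, let $S\subset\R$ be finite, and let $\eps>0$. Put $S_e=S\cap g_e^{-1}(S)$. There are a nonempty finite set $W$, permutations $\pi_0,\pi_1$ of $W$, and strictly increasing maps $t_w:S\to\Z$, $w\in W$, such that for each $e\in\{0,1\}$ the identity
\begin{equation}\label{eq:equiv}
t_{\pi_ew}(g_ey)=t_w(y),\qquad y\in S_e,
\end{equation}
holds for all but at most $\eps|W|$ elements $w$.
\end{lemma}

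\begin{proof}
Let $L$ be large. Let $P_e$ be the set of strictly increasing maps $S_e\to\{1,\dots,L\}$, which we identify with their ranges. For a strictly increasing $t:S\to\{1,\dots,L\}$, put
$$b(t)=\bigl(\delta_{t\circ g_e|_{S_e}}-\delta_{t|_{S_e}}\bigr)_{e=0,1}\in\ell_1(P_0)\oplus_1\ell_1(P_1).$$
We claim that some convex combination of the vectors $b(t)$ has norm less than $\eps$. Otherwise, the Hahn--Banach theorem gives functions $F_e:P_e\to[-1,1]$ such that
\begin{equation}\label{eq:sep}
\sum_{e=0,1}\bigl(F_e(t\circ g_e|_{S_e})-F_e(t|_{S_e})\bigr)\ge\eps\qquad\text{for every }t.
\end{equation}
Fix a finite partition of $[-1,1]$ into intervals of length at most $\eps/3$. Colour each $|S_e|$-element subset of $\{1,\dots,L\}$ by the interval containing its value under $F_e$. If $L$ is large enough in terms of $|S|$ and $\eps$, Ramsey's theorem gives a set of size $|S|$ that is homogeneous for both colourings. The map $t$ with this range violates \eqref{eq:sep}, and the claim is proved.

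We may take the convex combination to be rational. Allowing repetitions, we write it as $|W|^{-1}\sum_{w\in W}b(t_w)$. For fixed $e$ and $a\in P_e$, let
$$W_a=\{w:t_w|_{S_e}=a\},\qquad W_a'=\{w:t_w\circ g_e|_{S_e}=a\}.$$
These sets form two partitions of $W$, and $\sum_a\bigl||W_a|-|W_a'|\bigr|<\eps|W|$. For each $a$, map $\min\{|W_a|,|W'_a|\}$ elements of $W_a$ injectively into $W_a'$. Any extension to a permutation $\pi_e$ has the required property.
\end{proof}

We now construct the matrices. Let $g_0$ be the increasing piecewise linear map with breakpoints in $\{-1,\frac12\}+2\Z$ determined by
$$g_0(-1)=\tfrac18,\qquad g_0(\tfrac12)=\tfrac14,\qquad g_0(y+2)=g_0(y)+2.$$
Put $g_1(y)=g_0(y-1)+1$. All indices $e\in\{0,1\}$ will be read modulo $2$. Then
\begin{equation}\label{eq:round}
g_k\bigl([k-1,k+\tfrac12]\bigr)\subset(k,k+\tfrac12),\qquad k\in\Z.
\end{equation}

Fix $n\ge1$ and $c_1,\dots,c_n\in\{1,i\}$. The objects below depend on a further integer $K$, which will tend to infinity while $n$ stays fixed. Let $S$ consist of $0,1,\dots,2K-1$ and their images under all compositions of at most $n$ of the maps $g_0,g_1$. Take $W$, $\pi_e$ and $t_w$ from Lemma \ref{lem:ramsey} with $\eps=1/K$. Since free groups are residually finite, there is a finite group $\Gamma$ with generators $a_{l,e}$, $1\le l\le n$, $e\in\{0,1\}$, in which no nonempty reduced word of length at most $K$ is trivial. Put
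$$\cI=W\times\Z_{2K}\times\Gamma\times\{0,1\}^n,\qquad D=|\cI|.$$
The time of $(w,k,a,b)\in\cI$, where $0\le k<2K$, is defined to be $t_w(k)$.

Consider the following permutation matrices on $\ell_2(\cI)$. The shift $\tau$ replaces $k$ by $k+1$, the involution $\beta_l$ flips the $l$-th bit of $b$, and
$$U_l:(w,k,a,b)\mapsto(\pi_kw,\,k,\,a_{l,k}a,\,b).$$
Finally, set
\begin{equation}\label{eq:A}
Z=\tau^2,\qquad d_l=\frac{1+c_l\beta_l\tau}{\sqrt2},\qquad A_m=U_1d_1U_2d_2\cdots U_md_m,\qquad A=A_n.
\end{equation}
The matrices $Z,\beta_1,\dots,\beta_n$ commute with all the matrices just defined, and $\|A_m\|_\infty\le2^{n/2}$. For a function $\varphi$ on $(-\pi,\pi]$, we denote by $\varphi(Z)$ the operator equal to $\varphi(\theta)$ on the eigenspace $Z=e^{i\theta}$.

The first property of these matrices is that they give conjugate pairs. Let $h(m)=-i$ for $m\ge1$ and $h(m)=i$ for $m\le0$.

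\begin{lemma}\label{lem:conj}
For each $m\in\Z$ there is a coordinate projection $Q$ on $\ell_2(\cI)$, defined by a condition on $(w,k)$ and of rank $o(D)$ as $K\to\infty$, such that
$$(\cT-h(m))(Z^mA)=(\cT-h(m))(Z^mAQ).$$
\end{lemma}

\begin{proof}
Call $w$ good if \eqref{eq:equiv} holds at every step of every path $w,\pi_{e_1}w,\pi_{e_2}\pi_{e_1}w,\dots$ with $n$ steps. As the $\pi_e$ are permutations, at most $2^{n+1}|W|/K$ elements are not good. Let $1-Q$ be the projection onto the indices $(w,k,a,b)$ with $w$ good and $2|m|\le k<2K-n-2|m|$. Then $Q$ has rank $o(D)$.

Consider a nonzero entry of $Z^mA$ in a column $(w_0,k_0,a,b)$ of this kind. By \eqref{eq:A}, its row index begins with $(w_n,k_n+2m)$, where
$$k_j-k_{j-1}\in\{0,1\},\qquad w_j=\pi_{k_j}w_{j-1},\qquad1\le j\le n.$$
No reduction modulo $2K$ occurs. Put $y_0=k_0$ and $y_j=g_{k_j}(y_{j-1})$. All these points lie in $S$. By \eqref{eq:round} and induction, $k_j<y_j<k_j+\frac12$ for $j\ge1$. By \eqref{eq:equiv}, the time of the column is $t_{w_0}(k_0)=t_{w_n}(y_n)$. The time of the row is $t_{w_n}(k_n+2m)$. Since $t_{w_n}$ is strictly increasing, the row is later than the column if $m\ge1$ and earlier if $m\le0$. Hence $\cT-h(m)$ annihilates $Z^mA(1-Q)$.
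\end{proof}

The second property describes the singular values. Put
$$s_l(\theta)=\begin{cases}|\cos(\theta/2)|&\text{if }c_l=1,\\|\sin(\theta/2)|&\text{if }c_l=i,\end{cases}\qquad\nu_{m,\theta}=\mu_{s_1(\theta)}\boxtimes\cdots\boxtimes\mu_{s_m(\theta)}.$$

\begin{lemma}\label{lem:dist}
If $I\subset(-\pi,\pi)$ is a finite union of intervals, $1\le m\le n$ and $1\le q<\infty$, then
$$\lim_{K\to\infty}\frac1D\|\mathbf1_I(Z)A_m\|_{S_q}^q=\frac1{2\pi}\int_I\int x^{q/2}\ud\nu_{m,\theta}(x)\ud\theta.$$
\end{lemma}

\begin{proof}
The joint eigenspaces $Z=e^{i\theta}$, $\beta_l=\omega_l$, where $e^{iK\theta}=1$ and $\omega\in\{\pm1\}^n$, all have the same dimension. Separating even and odd $k$, we identify each of them with $\mathbb C^2\otimes\ell_2(W\times\Gamma)$ in such a way that
$$\tau=e^{i\theta/2}\sigma,\qquad\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad U_l=\begin{pmatrix}\pi_0\otimes a_{l,0}&0\\0&\pi_1\otimes a_{l,1}\end{pmatrix}.$$
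Thus $\sigma,U_1,\dots,U_n$ define a representation of $\Z_2*\mathbb F_n$. A word with an odd number of letters $\sigma$ is off-diagonal. Any other nontrivial element is a nonempty reduced word in the $U_l$ and $\sigma U_l\sigma$. Its diagonal entries act on $\Gamma$ by nonempty reduced words in the $a_{l,e}$. Hence all nontrivial elements of length at most $K$ have trace zero.

For large $K$ we may therefore compute any fixed normalized moment of $A_m^*A_m$ as if $\sigma$ were a symmetry of trace zero and the $U_l$ were Haar unitaries, all freely independent. In that model $U_l^*A_{l-1}^*A_{l-1}U_l$ is free from $d_l$, and
$$d_ld_l^*=1+\operatorname{Re}(\omega_lc_le^{i\theta/2})\,\sigma$$
has distribution $\mu_{s_l(\theta)}$. By induction, $A_m^*A_m$ has distribution $\nu_{m,\theta}$. It remains to approximate $x^{q/2}$ uniformly by polynomials on $[0,2^n]$ and to pass to the limit in the Riemann sums over $\theta$.
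\end{proof}

We prove the easier half of the theorem first.

\begin{proof}[Proof of the upper bound for $V<1$]
If $V=0$, then $X$ is a Hilbert space and all the claims are clear. If $0<V<1$, then by Lemma \ref{lem:interp} the space $L^p(\T;X)$, with $p$ from \eqref{eq:exp}, is obtained by iterated interpolation from the spaces $L^{q_j}(\T;S_{q_j})$. Hence
$$\hbar_{p,X}\le\prod_j\hbar_{q_j,S_{q_j}}^{\kappa_j}<\infty,$$
and $X$ is UMD. Whenever $\kappa_j>0$ we have $1/q_j^*=(1-V)/2$. So by \eqref{eq:long} the product equals $\cot(\pi(1-V)/4)=\tan(\pi(1+V)/4)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main} for $0<V<1$]
Put $\gamma=(1+V)/2<1$. Fix an integer $J\ge2$ and set $\delta=2^{-J}$. Below, $\rho$ runs over $2^{-1},\dots,2^{-J}$, and $I_\rho=\{\theta:\rho\le|\theta|<2\rho\}$. The constants implicit in $\lesssim$ and $\asymp$ may depend on $X$, but not on $J$, $\rho$ or $K$. The argument has four steps.

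\smallskip
\emph{Step 1. From matrices to tensors.} Let $n_0=0$, and choose successively integers
$$N_j\ge5(1+n_{j-1})\delta^{-2},\qquad n_j=n_{j-1}+N_j,\qquad1\le j\le r.$$
We use the construction \eqref{eq:A} with $n=n_r$. In the $j$-th block, $n_{j-1}<l\le n_j$, we take $c_l=i$ if $\Delta_j<0$ and $c_l=1$ otherwise. For $|\theta|\le1$ we have $\theta^2/5\le\sin^2(\theta/2)\le\theta^2/4$. So for $\theta\in I_\rho$ the $j$-th block contributes at least $1+n_{j-1}$ to $\sum_ls_l(\theta)^2$, and
\begin{equation}\label{eq:v}
1\le\sum_{l\le n_j}s_l(\theta)^2\asymp v_j(\rho):=\begin{cases}N_j\rho^2&\text{if }\Delta_j<0,\\N_j&\text{if }\Delta_j\ge0.\end{cases}
\end{equation}

For $\alpha\in\cI$, let $b_j(\alpha)$ be its string of bits in the $j$-th block. To an $\cI\times\cI$ matrix $x$ we assign the tensor
$$\iota(x)=\sum_{\alpha,\alpha'}x_{\alpha\alpha'}\,e_\alpha\otimes e_{b_2(\alpha)}\otimes\cdots\otimes e_{b_r(\alpha)}\otimes e_{\alpha'}\in X.$$
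If $M$ is its $j$-th cut, then, after deleting zero rows and columns, $MM^*=\mathcal E_j(xx^*)$. Here $\mathcal E_j$ is the pinching that keeps the entries whose two indices agree in all bits $l>n_j$. In particular, $\iota$ has the following properties.
\begin{itemize}
\item[(a)] It commutes with $\cT$, and it turns left multiplication by $\varphi(Z)$ into an operator on $H_0$ of norm at most $\sup|\varphi|$.
\item[(b)] Every cut of $\iota(x)$ has rank at most $D$, Hilbert--Schmidt norm $\|x\|_{S_2}$, and operator norm at most $2^{n/2}\|x\|_\infty$.
\end{itemize}
Fix a free ultrafilter $\mathcal U$ on the values of $K$. For bounded functions $\varphi$, define
$$\cN(\varphi)=\lim_{\mathcal U}D^{-1/p}\|\iota(\varphi(Z)A)\|_X.$$
By (b) and \eqref{eq:prod}, this is a finite seminorm. By (a), $|\varphi_1|\le|\varphi_2|$ implies $\cN(\varphi_1)\le\cN(\varphi_2)$.

\smallskip
\emph{Step 2. The size of dyadic pieces.} We have
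$$A_lA_l^*-A_{l-1}A_{l-1}^*=\tfrac12\beta_l\,A_{l-1}U_l(c_l\tau+\bar c_l\tau^*)U_l^*A_{l-1}^*.$$
Every nonzero entry of this matrix changes the $l$-th bit, whereas $A_{n_j}$ and $Z$ do not change the bits $l>n_j$. Hence $\mathcal E_j(AA^*)=A_{n_j}A_{n_j}^*$, and $x_\rho=\iota(\mathbf1_{I_\rho}(Z)A)$ satisfies
$$\|x_\rho\|_{j,q}=\|\mathbf1_{I_\rho}(Z)A_{n_j}\|_{S_q}.$$
Lemmas \ref{lem:dist} and \ref{lem:free}, together with \eqref{eq:v}, give
\begin{equation}\label{eq:cuts}
\lim_{K\to\infty}D^{-1/q}\|x_\rho\|_{j,q}\lesssim\rho^{1/2}\Bigl(\frac\rho{v_j(\rho)}\Bigr)^{1/q-1/2},\qquad1\le q<\infty.
\end{equation}
Moreover, $D^{-1}\|x_\rho\|_2^2\to\rho/\pi$, because $\nu_{n,\theta}$ has mean one. Now $\kappa_j(1/q_j-1/2)=\Delta_j/2$, and
$$\prod_j\Bigl(\frac\rho{v_j(\rho)}\Bigr)^{\Delta_j/2}=\Lambda\rho^{V/2},\qquad\text{where }\Lambda=\prod_jN_j^{-\Delta_j/2}.$$
The first inequality in \eqref{eq:prod} thus gives $\cN(\mathbf1_{I_\rho})\lesssim\Lambda\rho^{(1+V)/2}$. The second gives $\rho\lesssim\cN(\mathbf1_{I_\rho})\Lambda^{-1}\rho^{(1-V)/2}$. Therefore
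\begin{equation}\label{eq:size}
\cN(\mathbf1_{I_\rho})\asymp\Lambda\rho^\gamma.
\end{equation}

\smallskip
\emph{Step 3. Transference.} Fix $m\in\Z$ and take $Q$ from Lemma \ref{lem:conj}. By (b), every cut of $\iota(Z^mAQ)$ has rank at most $D$, operator norm at most $2^n$, and Hilbert--Schmidt norm $o(D^{1/2})$. Its $S_q$-norm is then $o(D^{1/q})$ for every $q<\infty$. By \eqref{eq:prod}, $\|\iota(Z^mAQ)\|_X=o(D^{1/p})$. We already know that $\hbar_{s,X}<\infty$, so Lemmas \ref{lem:tri} and \ref{lem:conj} yield
$$\|\cT\iota(Z^mA)-h(m)\iota(Z^mA)\|_X=o(D^{1/p}).$$
The left-hand side is also $O(D^{1/p})$ uniformly in $m$. We may therefore sum against the Fourier coefficients of a smooth function $\varphi$. Another application of Lemma \ref{lem:tri} gives
\begin{equation}\label{eq:transfer}
\cN\bigl(\cH\varphi+i\widehat\varphi(0)\bigr)\le\hbar_{s,X}\,\cN(\varphi),\qquad\varphi\in C^\infty(\T).
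\end{equation}

\smallskip
\emph{Step 4. The power function.} Let $B=\{\delta\le|\theta|<1\}$ and $f=|\theta|^{-\gamma}\mathbf1_B$. Fix a smooth function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$g(\theta)=|\theta|^{-\gamma}\chi(\theta),\qquad\varphi(\theta)=g(\theta)-(2\delta)^{-\gamma}g\Bigl(\frac\theta{2\delta}\Bigr).$$
Then $\varphi$ is smooth and $0\le\varphi\le f$. We claim that
\begin{equation}\label{eq:power}
\Bigl|\cH\varphi(\theta)+i\widehat\varphi(0)-\tan\frac{\pi\gamma}2\,\sgn(\theta)|\theta|^{-\gamma}\Bigr|\lesssim1+\frac{\delta^{1-\gamma}}{|\theta|},\qquad\theta\in B.
\end{equation}
Let $\cH_\R$ be the Hilbert transform on the line. The boundary values of $(-iz)^{-\gamma}$ show that $\cH_\R|\theta|^{-\gamma}=\tan(\pi\gamma/2)\sgn(\theta)|\theta|^{-\gamma}$. The function $|\theta|^{-\gamma}-g$ is smooth and decays like a power, so its transform is bounded on $[-1,1]$. Also, $|\cH_\R g(\theta)|\lesssim1/|\theta|$ for $|\theta|\ge\frac12$, so the second term of $\varphi$ contributes $O(\delta^{1-\gamma}/|\theta|)$ on $B$. Finally, the kernels of $\cH$ and $\cH_\R$ differ by a bounded function on $[-2,2]$, and $\|\varphi\|_1\lesssim1$. This proves \eqref{eq:power}.

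By \eqref{eq:size}, the right-hand side of \eqref{eq:power}, restricted to $B$, has seminorm at most a constant times
$$\Lambda\sum_\rho\bigl(\rho^\gamma+(\delta/\rho)^{1-\gamma}\bigr)\lesssim\Lambda.$$
Combining this with \eqref{eq:transfer} and the monotonicity of $\cN$, we obtain
\begin{equation}\label{eq:last}
\Bigl(\tan\frac{\pi\gamma}2-\hbar_{s,X}\Bigr)\cN(f)\lesssim\Lambda.
\end{equation}

On the other hand, the UMD space $X$ has some cotype $b<\infty$, and the cotype inequality passes to $\cN$. The function $f$ is the sum of the $J$ disjointly supported functions $f\mathbf1_{I_\rho}$. Each of them has seminorm comparable to $\Lambda$, and changing their signs does not change the seminorm of the sum. Hence $\cN(f)\gtrsim J^{1/b}\Lambda$. Now \eqref{eq:last} gives $\tan(\pi\gamma/2)-\hbar_{s,X}\lesssim J^{-1/b}$, and \eqref{eq:main} follows on letting $J\to\infty$.
\end{proof}

\begin{proof}[Proof that $X$ is not UMD for $V\ge1$]
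Let $0<\eta<1/V$. By \eqref{eq:convex}, $X_{\eta\Delta}=[X_0,X_\Delta]_\eta$, and $X_0$ is a Hilbert space. Applying \eqref{eq:main} to $X_{\eta\Delta}$, we get
$$\tan\frac{\pi(1+\eta V)}4\le\hbar_{2,X_{\eta\Delta}}\le\hbar_{2,X}^\eta.$$
Letting $\eta\uparrow1/V$ shows that $\hbar_{2,X}=\infty$.
\end{proof}

\section{Applications}

\subsection{The problems of Ruan and Qiu}

\begin{corollary}
Neither $C$ nor $R$ has $\mathrm{OUMD}_p$ for any $1<p<\infty$.
\end{corollary}

\begin{proof}
By \eqref{eq:SpE}, $S_p[C]=C_p\otimes_hC_\infty\otimes_hC_{p'}$ and $S_p[R]=C_p\otimes_hC_1\otimes_hC_{p'}$. In both cases $V=1/p+1/p'=1$. Apply Theorem \ref{thm:main} and \eqref{eq:oumd}.
\end{proof}

Qiu's question has a negative answer already for three factors: the space $C_{4/3}\otimes_hC_4\otimes_hC_{4/3}$ has $V=1$ and so is not UMD.

\subsection{Schatten classes and the spaces $\ell_q$}
We give $\ell_q$ its natural operator space structure, that of the diagonal of $S_q$. Musat's condition \eqref{eq:par} turns out to be necessary even for this commutative space.

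\begin{theorem}
Let $1<p,q<\infty$, let $E=S_q$ or $E=\ell_q$, and put $V=2|1/p-1/q|+|1-2/q|$. Then $E$ has $\mathrm{OUMD}_p$ if and only if $V<1$. In that case $\hbar_{p,S_p[E]}\ge\tan(\pi(1+V)/4)$, and equality holds by \eqref{eq:long}.
\end{theorem}

For example, $S_q$ and $\ell_q$ have $\mathrm{OUMD}_2$ precisely when $4/3<q<4$.

\begin{proof}
We have $S_p[S_q]=C_p\otimes_hC_q\otimes_hC_{q'}\otimes_hC_{p'}$, so that
$$\Delta_1=\Delta_3=\frac1p-\frac1q,\qquad\Delta_2=\frac2q-1.$$
For $V<1$, the property $\mathrm{OUMD}_p$ is Musat's theorem \cite[Appendix]{Qiu}, and the upper bound for the norm is contained in Theorem \ref{thm:main}. Both pass from $S_q$ to its subspace $\ell_q$.

It remains to prove the lower bound for $S_p[\ell_q]$ when $V<1$. Indeed, the spaces $S_p[\ell_q]$ form an interpolation scale \cite{Pis98} containing the Hilbert space $S_2[\ell_2]$. The argument at the end of Section 3 then shows that $S_p[\ell_q]$ is not UMD for $V\ge1$, and \eqref{eq:oumd} applies.

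If $\Delta_1\Delta_2\ge0$, then $V=|1-2/p|$, and the required bound is the scalar norm $\cot(\pi/(2p^*))$. Otherwise, passing to the dual space $S_{p'}[\ell_{q'}]$ if necessary, we may assume that $\Delta_1=\Delta_3>0>\Delta_2$. We repeat the proof of \eqref{eq:main} with a different map $\iota$.

Take $n\ge5\delta^{-2}$ and $c_l=i$ for all $l$. All the matrices to which $\iota$ is applied commute with the $\beta_l$. They therefore split over the joint eigenspaces of the $\beta_l$ as $x=\bigoplus_\omega x(\omega)$, $\omega\in\{\pm1\}^n$, with $x(\omega)$ acting on $\ell_2(W\times\Z_{2K}\times\Gamma)$. Put
$$\iota(x)=\sum_\omega\sum_{\alpha,\alpha'}x(\omega)_{\alpha\alpha'}\,e_\alpha\otimes e_\omega\otimes e_\omega\otimes e_{\alpha'}\in S_p[\ell_q].$$
The three cuts of this tensor have the same nonzero singular values as
$$\Bigl(\sum_\omega x(\omega)x(\omega)^*\Bigr)^{1/2},\qquad x,\qquad\Bigl(\sum_\omega x(\omega)^*x(\omega)\Bigr)^{1/2},$$
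respectively. This gives (b). Property (a) holds because neither $Z$ nor the time involves the bits. Averaging over the signs one at a time, we find that
$$\sum_\omega A(\omega)A(\omega)^*=\sum_\omega A(\omega)^*A(\omega)=2^n\,\mathrm{Id}.$$
So \eqref{eq:cuts} holds with $v_1=v_3=2^n$ and, by Lemmas \ref{lem:dist} and \ref{lem:free}, with $v_2=n\rho^2$. Hence \eqref{eq:size} holds with $\Lambda=2^{-n\Delta_1}n^{-\Delta_2/2}$. Steps 3 and 4 use only (a), (b), \eqref{eq:size} and Lemma \ref{lem:tri}. That lemma holds in $S_p[\ell_q]$ with the constant $\hbar_{p,S_p[\ell_q]}$, since this subspace is invariant under the isometries $R_\theta$. The lower bound follows.
\end{proof}

\subsection{Orthogonal martingales and endpoint estimates}
We end by returning to the setting of \cite{OY}, where the martingale notions below are defined. We regard the space $X$ in \eqref{eq:X} as a real Banach space.

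\begin{corollary}
Suppose that $V<1$, and let $1/p=(1+1/p_0-1/p_r)/2$. If $M,N$ are orthogonal $X$-valued martingales and $N$ is weakly differentially subordinate to $M$, then
$$(\mathbb E\|N_t\|^p)^{1/p}\le\tan\frac{\pi(1+V)}4\,(\mathbb E\|M_t\|^p)^{1/p},\qquad t\ge0,$$
and the constant is the best possible. If $V\ge1$, in particular if $X=S_p[C]$, then there is no finite $c$ such that
$$\int_\T\|\cH f\|\ud\theta\le c\int_\T(1+\|f\|)\log(1+\|f\|)\ud\theta$$
for all step functions $f:\T\to X$.
\end{corollary}

\begin{proof}
By \cite[Theorem 3.1]{OY}, the best constant in the first inequality is $\hbar_{p,X}$. Its value is given by Theorem \ref{thm:main} and \eqref{eq:long}. By \cite[Subsection 4.3]{OY}, the second inequality would imply that $X$ is UMD, contrary to Theorem \ref{thm:main}.
\end{proof}

\end{document}
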